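\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,mathpazo}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newcommand{\para}[1]{\par\medskip\noindent\refstepcounter{equation}(\theequation)\ \emph{#1}\ }
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}\ }
\renewcommand{\labelenumi}{(\roman{enumi})}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\swapnumbers
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\cA}{\mathscr{A}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
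\newcommand{\WW}{\mathrm{WW}}
\newcommand{\rev}{\mathrm{rev}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\FPdim}{FPdim}

\begin{document}
\title{\textbf{Lattice trivializations of Crane--Yetter theories}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Localizing a Reshetikhin--Turaev theory to points amounts to trivializing its anomaly, the
$4$-dimensional Crane--Yetter theory. The lattice form of this problem asks for a quantum cellular
automaton which disentangles the Walker--Wang Hamiltonian, and such automata have been conjectured
to reproduce the Witt group of non-degenerate braided fusion categories. We solve the lattice
problem for finite-dimensional spins: the Walker--Wang Hamiltonian of a unitary modular category
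can be disentangled \emph{if and only if} the category is Witt equivalent to one with integer
quantum dimensions. The conjectured correspondence therefore fails for the Fibonacci and Ising
categories, for $\mathrm{SU}(2)_k$ with $k\neq 1,4$, and whenever the central charge is not an
integer. The obstruction comes from a structure theorem for commuting projections on a ring of
anyons. For integral categories, the automaton exchanges the two sides of a periodic Heegaard
surface.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\para{Background.}
The Reshetikhin--Turaev theory of a modular category $\cC$ lives on the boundary of an invertible
$4$-dimensional theory, that of Crane and Yetter \cite{walker}. Freed, Scheimbauer and Teleman
\cite{fst} extend the former down to points by trivializing the latter. They do so by adjoining new
objects to the $3$-category of fusion categories, over every class in the Witt group of \cite{dmno}.
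The new objects are formal, and one would like to build them from something concrete.

A lattice of quantum spins offers a candidate. There, Crane--Yetter theory is described by the
Walker--Wang Hamiltonian \cite{ww}, and the natural trivialization is a \emph{quantum cellular
automaton} (QCA) which turns that Hamiltonian into a sum of single-site terms. Cutting the QCA along
a plane leaves a $2$-dimensional \emph{invertible subalgebra} \cite{haahinv}, which carries the
anyons of $\cC$ and plays the part of the point generator. Such QCAs were found for several abelian
theories \cite{hfh,haah,shirley}. This led to the conjecture, stated in \cite{shirley}, that
$3$-dimensional QCAs are classified by the Witt group, with the QCA of a class disentangling its
Walker--Wang model. If so, the picture of \cite{fst} would be realized by finite lattice systems.

\para{Hamiltonians from categories.}
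A \emph{spin system} assigns a finite-dimensional Hilbert space to each site of $\bZ^3$. A QCA is a
$*$-automorphism of its algebra of local operators which, together with its inverse, enlarges
supports by at most a fixed distance. By a \emph{Hamiltonian} we mean a locally finite family of
commuting orthogonal projections, its \emph{terms}, whose supports have bounded diameter. A set of
terms \emph{implies} a projection $p$ if their joint range lies in the range of $p$. A Hamiltonian
is \emph{trivial} if it consists of one rank-one projection on each site.

Let $\cC$ be a unitary modular category. Its Walker--Wang Hamiltonian $\WW(\cC)$ places the space
\[
\bigoplus\nolimits_{a_1,\dots,a_6\in\Irr\cC}\Hom(\one,a_1\otimes\dots\otimes a_6)
\]
at each vertex of the cubic lattice, with one label $a_i$ for each half-edge. An \emph{edge term}
matches the labels on the two halves of an edge. A \emph{face term} imposes the four surrounding
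edge terms and inserts a loop around the face, colored by $\omega=\sum_a d_a\,a/\dim\cC$.
Appendix~\ref{skein} recalls the properties we use.

\para{Formulation of the problem.}\label{moves}
Call two Hamiltonians \emph{equivalent} if they are connected by finitely many of these moves:
\begin{enumerate}\itemsep0ex
\item[(a)] adding or removing extra spins which carry a trivial Hamiltonian;
\item[(b)] conjugating by a QCA;
\item[(c)] replacing $H$ by a Hamiltonian $H'$ on the same spins, where the terms of $H'$ commute
with those of $H$, and each term of either one is implied by the terms of the other within a
uniformly bounded distance.
\end{enumerate}
Move (c) includes the familiar change of local generators for a stabilizer group, used in
\cite{hfh}. A Hamiltonian \emph{can be disentangled} if it is equivalent to a trivial one. No
translation invariance is required of the moves, and the spin dimensions need not be bounded. The
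problem is to find all $\cC$ for which $\WW(\cC)$ can be disentangled.

\para{The answer.}
We prove that this happens exactly when $\cC$ is Witt equivalent to an \emph{integral} modular
category, one whose Frobenius--Perron dimensions are all integers (Theorem~\ref{main}). In
particular:
\begin{enumerate}\itemsep0ex
\item the answer depends only on the Witt class of $\cC$;
\item the central charge of $\cC$ must be an integer, so the classes which can be disentangled form
a subgroup of infinite index in the unitary Witt group;
\item the Fibonacci and Ising models cannot be disentangled, nor can those of $\mathrm{SU}(2)_k$
for $k\neq1,4$;
\item every integral unitary modular category, abelian or not, has an explicit disentangling QCA.
\end{enumerate}

\para{Commentary.}
Irrational dimensions are not in themselves an obstruction: the doubled Fibonacci model is
disentangled by a circuit. What matters are the dimensions which survive after all possible anyon
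condensation. All known integral modular categories are weakly group-theoretical, and these are
Witt equivalent to pointed ones \cite{natale}. If the question of Etingof, Nikshych and Ostrik
\cite{eno} on weakly group-theoretical categories has a positive answer, then finite spins see only
the classical Witt group of finite quadratic groups.

The theorem concerns Hamiltonians, up to the moves in \S\ref{moves}. We do not exclude a QCA which
produces the Fibonacci ground \emph{state} from a product state while being unrelated, through
those moves, to the Walker--Wang terms. Nor do we classify all $3$-dimensional QCAs.

\para{Related prior work.}
The first disentangling QCA is due to Haah, Fidkowski and Hastings \cite{hfh}, for the three-fermion
theory. Haah \cite{haah} treated quadratic forms over prime fields, and Shirley et al.\
\cite{shirley} the theories $\mathrm{U}(1)_{2^n}$. For recent developments see \cite{semion,yang},
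and see \cite{jst} for infinite-dimensional sites. We know of no earlier obstruction to
disentangling a modular Walker--Wang model by an arbitrary QCA.

Several ingredients have clear ancestors. Integrality governs which fusion categories act on
tensor product spin chains, and the regular object is used there much as we use it; see Evans and
Jones \cite{ej}. Lemma~\ref{cut} is a categorical version of the decomposition of commuting
Hamiltonians by Bravyi and Vyalyi \cite{bv}, in the spirit of the passage from commuting projectors
to separable algebras in \cite{gjf}. The Heegaard surface with its two families of curves goes back
to Roberts \cite{roberts}.

\para{Extended summary.}
\begin{enumerate}\itemsep0ex
\item[1.] Section~\ref{obstruction} states the main theorem and derives the obstruction. A QCA
yields a ring of anyons whose multiplicity matrix has rank one.
\item[2.] Section~\ref{rings} finds the possible multiplicity matrices of rings
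(Theorem~\ref{ringthm}).
\item[3.] Section~\ref{construction} builds the QCA of an integral category
(Theorem~\ref{integral}).
\item[4.] Section~\ref{centers} disentangles Drinfeld centers (Theorem~\ref{center}) and completes
the proof.
\item[A.] The Appendix states the facts we use about skein spaces and lattice models.
\end{enumerate}

\subsection*{Notation and abbreviations.}
\begin{itemize}\itemsep0ex
\item $\Irr\cC$ = simple objects of $\cC$; $d_a$ = Frobenius--Perron dimension of $a$
\item $Z(\cF)$ = Drinfeld center; $\cC^\rev$ = $\cC$ with the reversed braiding
\item $A$ = a maximal connected \'etale algebra in $\cC$
\item $\cC_0$ = the category of local $A$-modules, which we call the \emph{core} of $\cC$. It has no
non-trivial connected \'etale algebra, and is the unique category with this property in the Witt
class of $\cC$ \cite[Thm.~5.13]{dmno}
\item A \emph{leg} of a set of vertices is a half-edge pointing out of that set
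\item Distances in $\bZ^3$ are measured in the maximum norm
\end{itemize}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main result: the obstruction}\label{obstruction}

\begin{maintheorem}\label{main}
For a unitary modular category $\cC$, the following are equivalent:
\begin{enumerate}\itemsep0ex
\item $\WW(\cC)$ can be disentangled;
\item the core $\cC_0$ is integral;
\item $\cC$ is Witt equivalent to an integral modular category.
\end{enumerate}
\end{maintheorem}

Clearly (ii) implies (iii). Conversely, the dimension of a local module is that of its underlying
object divided by $d_A$. So the core of an integral category has rational dimensions, and these are
integers, being algebraic integers. Since the core depends only on the Witt class, (iii) implies
(ii). We prove (i)$\Rightarrow$(ii) in this section and the next, and (ii)$\Rightarrow$(i) in
\S\S\ref{construction}--\ref{centers}.

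\begin{corollary}
If $\WW(\cC)$ can be disentangled, then the central charge $c \bmod 8$ of $\cC$ is an integer.
\end{corollary}

\begin{proof}
Passing to local modules preserves $c \bmod 8$ \cite{dmno}, so we may take $\cC$ integral. The
Galois group then fixes the character $a\mapsto d_a$, so its permutation action on $\Irr\cC$ fixes
$\one$. By the Galois symmetry of the normalized $T$-matrix \cite[Thm.~II]{dln}, the root of unity
$e^{-2\pi i c/24}$ is fixed by the square of every Galois automorphism. Its order therefore divides
$24$.
\end{proof}

\noindent
The Fibonacci and Ising categories have $c=14/5$ and $1/2$, while $\mathrm{SU}(2)_k$ has
$c=3-6/(k+2)$. This gives the examples in the Introduction.

\medskip
The obstruction is carried by the following kind of system.

\begin{definition}\label{ringdef}
A \emph{ring} in $\cC$ consists of objects $Y_j$ and self-adjoint projections
$p_j\in\End(Y_j\otimes Y_{j+1})$, for $j\in\bZ/4$, such that $p_j$ and $p_{j+1}$ commute on
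$Y_j\otimes Y_{j+1}\otimes Y_{j+2}$. Place the $Y_j$ in order on the equator of a $3$-ball, and the
duals of two objects $a,b$ at its poles. The $p_j$ act by commuting projections on the skein space
of this ball. The dimension of their joint range is the \emph{multiplicity} $n(a,b)$.
\end{definition}

\noindent
The multiplicity is additive in $a$ and in $b$. We evaluate it on objects of $\cC_0$ by forgetting
their $A$-action. The next statement is proved in \S\ref{rings}.

\begin{maintheorem}\label{ringthm}
For every ring in $\cC$ there is a real number $t$ such that
\[
\sum_{y\in\Irr\cC_0} n(x,y)\,d_y = t\,d_x\qquad\text{for all } x\in\Irr\cC_0,
\]
where the dimensions are taken in $\cC_0$.
\end{maintheorem}

We now show that a disentangling QCA gives a ring whose multiplicity matrix has rank one. The ring
is a collar of spins around the equator of a cube. Moving outward through the collar, the
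Walker--Wang terms are gradually exchanged for the disentangled ones.

\begin{proof}[Proof of Theorem~\ref{main}, (i)$\Rightarrow$(ii)]
Take a sequence of moves from $\WW(\cC)$ to a trivial Hamiltonian. Add all the extra spins at the
start, and never remove any. Since QCAs preserve the relation (c), all conjugations can be deferred
to the end. We obtain Hamiltonians $H_0,\dots,H_k$ on one spin system, with $k\geq1$, such that
\begin{itemize}\itemsep0ex
\item $H_0$ is $\WW(\cC)$ together with a trivial Hamiltonian on the extra spins;
\item consecutive Hamiltonians are related by move (c);
\item $H_k$ is the image of a trivial Hamiltonian under a QCA $\alpha$.
\end{itemize}
Choose an integer $r\geq1$ which bounds the diameters of all terms and the spread of
$\alpha^{\pm1}$. Take it so large that each term of any $H_i$ is implied by the terms of any $H_j$
supported in the $r$-neighborhood of its support. Put $R=100r$.

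\step{The collar.}
Let $K$ be the cube $[-2R,2R]^3$ and let $\delta(v)$ be the distance from $v$ to $K$. Define
\begin{align*}
T&=\{v:\ 0<\delta(v)<(k+2)R,\ |v_3|\le R\},\\
\Lambda_j&=\{v\in K\cup T:\ jR\le\delta(v)<(j+2)R\},\qquad 0\le j\le k.
\end{align*}
Let $\cS$ consist of the terms of $H_j$ supported in $\Lambda_j$, for all $j$. Its members commute,
because consecutive Hamiltonians commute and $\Lambda_i\cap\Lambda_j=\emptyset$ when $|i-j|\geq2$.

Some legs of $K$ point into $T$. The others are attached at vertices with $v_3>R$ or $v_3<-R$, and
we call them northern and southern. The members of $\cS$ preserve their labels. For $a\in\Irr\cC$,
let $N_a$ be the projection which gives the label $a^*$ to the leg at the north pole, and the label
$\one$ to all other northern legs. Define $S_b$ likewise in the south, and consider the projection
\[
\Pi_{ab}=N_a\,S_b\prod_{p\in\cS}p
\]
on the Hilbert space of the spins in $K\cup T$.

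\step{The collar is a ring.}
Put $X=\bigoplus_{a\in\Irr\cC}a$. By \S\ref{wwfacts}, the terms supported in $K$ cut the Hilbert
space of $K$ down to the skein space of a ball, with the object $X$ at each leg. Divide $T$ into
four quadrants $T_j$ around the vertical axis, and set
\[
Y_j=\cH(T_j)\otimes X^{\otimes m_j}.
\]
Here $\cH(T_j)$ is the Hilbert space of the spins in $T_j$, used as a multiplicity space, and $m_j$
counts the legs pointing into $T_j$.

Each remaining member of $\cS$ meets at most two consecutive quadrants. It is either supported in
$T$, or is a Walker--Wang edge or face term meeting both $K$ and $T$. In both cases it acts through
a morphism in some $\End(Y_j\otimes Y_{j+1})$: this is clear for the first kind, and follows from
\S\ref{wwfacts} for the second. When we sum over all polar labels, the endomorphisms of three
consecutive $Y_j$ act by a faithful $*$-representation. So these morphisms are commuting
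self-adjoint projections. Multiplying those assigned to each $j$ gives a ring, and
\begin{equation}\label{rankn}
n(a,b)=\operatorname{rank}\Pi_{ab}.
\end{equation}

\step{The ring is non-zero.}
Take a cube containing the $R$-neighborhood of $K\cup T$. Apply all the terms of $H_0$ inside it to
the \emph{empty} configuration, in which every label is $\one$ and the extra spins are in their
ground state. The resulting vector $\psi$ is the empty skein in a ball, so it is non-zero. Being a
projection of the empty configuration, it is not orthogonal to it. Hence $N_\one S_\one\psi\neq0$.
Our choice of $r$ ensures that $\psi$ is fixed by all of $\cS$, so
\begin{equation}\label{nonzero}
n(\one,\one)\geq1.
\end{equation}

\step{The ring has rank one.}
Call $p\in\cS$ \emph{crossing} if $\alpha^{-1}(p)$ is supported in neither of the half-spaces
$\{v_3>0\}$ and $\{v_3\le0\}$. Terms of $H_k$ are not crossing, since $\alpha^{-1}$ takes them to
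single sites. So the support of a crossing term satisfies $|v_3|\le3r$ and $\delta<(k+1)R$. Its
$2r$-neighborhood then lies in $K\cup T$. Having diameter less than $R$, that neighborhood lies in
a single $\Lambda_i$.

It follows that the terms of $H_k$ in the $r$-neighborhood of a crossing term $p$ are implied by
terms of $H_i$ belonging to $\cS$. They also imply $p$. We may thus replace every crossing term by
these terms of $H_k$ without changing the joint range. The new family need not commute, which is
harmless here.

After applying $\alpha^{-1}$, each member of the new family is supported in one of the two
half-spaces. So are $N_a$ and $S_b$, in the upper and lower one respectively. The joint range is
therefore a tensor product:
\[
\alpha^{-1}(\Pi_{ab})=\Pi^{+}_a\otimes\Pi^{-}_b,
\]
where the first factor does not depend on $b$, nor the second on $a$. An automorphism preserves the
normalized trace. With \eqref{rankn}, this gives non-negative rational numbers $u_a,v_b$ such that
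\[
n(a,b)=u_av_b\qquad\text{for all }a,b\in\Irr\cC.
\]

\step{Conclusion.}
Extend $u$ and $v$ additively to all objects. For $x\in\Irr\cC_0$, Theorem~\ref{ringthm} gives
\[
u_x\sum_{y\in\Irr\cC_0}v_yd_y=t\,d_x.
\]
The unit of $\cC_0$ is $A$, which contains $\one$. By \eqref{nonzero}, both $u_A$ and $v_A$ are
positive. Hence $d_x=u_x/u_A$ is rational, and so is an integer.
\end{proof}

\begin{remark}[Fibonacci]
Here the contradiction can be seen by hand. The category is its own core, and the proof in
\S\ref{rings} shows that the multiplicity matrix of any ring has the form
\[
\begin{pmatrix}m&m'\\ m'&m+m'\end{pmatrix},\qquad m,m'\in\bZ_{\geq0}.
\]
The determinant $m^2+mm'-m'^2$ vanishes only when $m=m'=0$, so the rank is never one.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rings of anyons}\label{rings}

We prove Theorem~\ref{ringthm} by showing that any ring has the multiplicities of a sum of
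topological interfaces from $\cC$ to itself, each carrying one point defect. A ring need not be
homogeneous, and it may have a large local degeneracy. It is enough that it can be cut at one place.

\begin{definition}
A biadditive function $n$ on a modular category $\cC$ is \emph{induced} if there are finitely many
fusion categories $\cG_i$, objects $E_i\in\cG_i$, and braided equivalences
$\cC\boxtimes\cC^\rev\simeq Z(\cG_i)$, with underlying functors
$F_i:\cC\boxtimes\cC^\rev\to\cG_i$, such that
\[
n(a,b)=\sum\nolimits_i\dim\Hom_{\cG_i}\big(E_i,F_i(a\boxtimes b)\big).
\]
\end{definition}

\begin{lemma}\label{cut}
The multiplicity of a ring is induced.
\end{lemma}

\begin{proof}
Identify $\cC\boxtimes\cC^\rev$ with $Z(\cC)$, and put $z=a\boxtimes b$. The skein space in
Definition~\ref{ringdef} is $\Hom(z,Y_1\otimes\dots\otimes Y_4)$. Carrying an object $Q$ around the
back of the sphere takes it over one polar strand and under the other. This is the \emph{rotation}
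\[
\rho_Q:\Hom(z,P\otimes Q)\xrightarrow{\ \sim\ }\Hom(z,Q\otimes P)
\]
defined by the half-braiding of $z$ and the pivotal structure. It is natural in $P$ and $Q$, and
$\rho_{Q\otimes Q'}=\rho_Q\rho_{Q'}$.

Put $Y=Y_1$, and let $W\subset Y_2\otimes Y_3\otimes Y_4$ be the joint range of $p_2$ and $p_3$. We
may assume that $Y$ and $W$ are non-zero. Then $p_1$ and $p_4$ restrict to projections
\[
p\in\End(Y\otimes W),\qquad p'\in\End(W\otimes Y),
\]
which commute both on $W\otimes Y\otimes W$ and on $Y\otimes W\otimes Y$. The number $n(a,b)$ is the
dimension of the joint range of $p$ and $\rho_Y\,p'\rho_Y^{-1}$ in $\Hom(z,Y\otimes W)$.

\step{The algebra at the cut.}
For $x,y\in\cC$, let $\cM(x,y)$ be the space of morphisms $f:Y\otimes x\to Y\otimes y$ which commute
with $p'$, in the sense that
\[
(p'\otimes1_y)(1_W\otimes f)=(1_W\otimes f)(p'\otimes1_x).
\]
These spaces contain all morphisms $1_Y\otimes g$. They are closed under composition and under
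tensoring on the right with identities. They are also closed under adjoints, because $p'$ is
self-adjoint. Finally, $p\in\cM(W,W)$.

The functor $x\mapsto\cM(x,\one)\subset\Hom(x,Y^*\otimes Y)$ is represented by a subobject
$B\subset Y^*\otimes Y$. Closure under composition makes $B$ a unital subalgebra, and so $Y$ is a
right $B$-module. The action $Y\otimes B\to Y$ belongs to $\cM(B,\one)$, which says that $p'$ is a
map of right $B$-modules. Frobenius reciprocity gives
$\cM(x,y)\cong\cM(x\otimes y^*,\one)\cong\Hom(x,B\otimes y)$. In other words, we have isomorphisms
\begin{equation}\label{free}
\Hom_B(B\otimes x,B\otimes y)\xrightarrow{\ \sim\ }\cM(x,y),\qquad g\mapsto1_Y\otimes_Bg,
\end{equation}
compatible with composition, where the source consists of left module maps. Each $\cM(x,x)$ is a
finite-dimensional $C^*$-algebra. Thus all free $B$-modules have semisimple endomorphism algebras,
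and the category of $B$-modules is semisimple. So $B$ is separable, and the $B$-bimodules in $\cC$
form a multi-fusion category $\cG$ \cite[\S2]{dmno}.

\step{The rest of the ring is a bimodule.}
By \eqref{free}, we have $p=1_Y\otimes_B\tilde p$ for an idempotent $\tilde p$ of the left module
$B\otimes W$. On the bimodule $B\otimes W\otimes Y$ we then have two idempotent bimodule maps,
$\tilde p\otimes1_Y$ and $1_B\otimes p'$. The injective map \eqref{free} takes them to
$p\otimes1_Y$ and $1_Y\otimes p'$, so they commute. Let $E\in\cG$ be their joint range.

For a bimodule $D$, with left and right actions $\ell$ and $\mu$, define
\[
\langle D\rangle_z=\Hom(z,D)\Big/
\big\{\mu\circ h-\ell\circ\rho_B(h)\ :\ h\in\Hom(z,D\otimes B)\big\}.
\]
This is an additive functor of $D$. If $P$ is a left module, then $\rho_Y$ carries the relations
for $D=P\otimes Y$ to those defining $Y\otimes_BP$. As $\Hom(z,-)$ is exact, we get an isomorphism
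$\langle P\otimes Y\rangle_z\cong\Hom(z,Y\otimes_BP)$, natural in $P$. Take $P=B\otimes W$ and
consider
\[
\Hom(z,W\otimes Y)\longrightarrow\langle B\otimes W\otimes Y\rangle_z
\xrightarrow{\ \sim\ }\Hom(z,Y\otimes W),
\]
where the first arrow inserts the unit of $B$. The composite is $\rho_Y$, so the first arrow is
also an isomorphism. It intertwines $p'$ with $1_B\otimes p'$, while the second arrow intertwines
$\tilde p\otimes1_Y$ with $p$. Therefore
\[
n(a,b)=\dim\langle E\rangle_z.
\]

\step{Passing to the center.}
The trace pairing identifies the dual of $\Hom(z,E)$ with $\Hom(E,z)$, which is the space of right
$B$-module maps $E\to z\otimes B^*$. Such a map annihilates the relations in $\langle E\rangle_z$
exactly when it is also left $B$-linear. Here $B^*$ is the dual bimodule, and $B$ acts on the left
through the half-braiding of $z$. Put $F(z)=z\otimes B\in\cG$, so that
$z\otimes B^*=F(z)\otimes_BB^*$. Since $\cG$ is rigid, we can move $B^*$ to the other side, and find
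an object $E'\in\cG$, independent of $z$, with
\[
n(a,b)=\dim\Hom_\cG\big(E',F(z)\big).
\]
Write $B$ as a sum of simple algebras $B_i$, and let $\cG_i$ be the fusion category of
$B_i$-bimodules. Then $F(z)=\bigoplus_iz\otimes B_i$, and $z\mapsto z\otimes B_i$ underlies a
braided equivalence $Z(\cC)\simeq Z(\cG_i)$ \cite{sch}. Take $E_i$ to be the component of $E'$ in
$\cG_i$.
\end{proof}

\begin{lemma}\label{restrict}
An induced function on $\cC$ restricts to an induced function on $\cC_0$.
\end{lemma}

\begin{proof}
It suffices to treat one summand $(\cG,E,F)$. The \'etale algebra $\widetilde A=A\boxtimes A$ lies in
$Z(\cG)$, so its modules in $\cG$ form a multi-fusion category $\cG'$. By \cite[Cor.~4.5]{sch}, the
center of $\cG'$ is the category of local $\widetilde A$-modules in $Z(\cG)$. That category is
$\cC_0\boxtimes\cC_0^\rev$, and the forgetful functor $F'$ to $\cG'$ sends $w$ to $F(w)$ with its
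module structure. The adjunction for free modules gives
\[
\Hom_\cG\big(E,F(w)\big)=\Hom_{\cG'}\big(E\otimes\widetilde A,F'(w)\big).
\]
The center of $\cG'$ has a simple unit, so $\cG'$ is indecomposable. Decompose its unit as
$\bigoplus_j\one_j$. Then $F'(w)$ is the sum of its components in the fusion categories
$\one_j\cG'\one_j$, and each component induces a braided equivalence from $Z(\cG')$ to
$Z(\one_j\cG'\one_j)$ \cite[Thm.~2.5.1]{kz}. This is the required form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ringthm}]
By the two lemmas, we may assume that $n(x,y)=\dim\Hom(E,F(x\boxtimes y))$ for a single fusion
category $\cG$ with center $\cC_0\boxtimes\cC_0^\rev$. Restrict $F$ to either factor. The right
adjoint of this central functor takes $\one$ to a connected \'etale algebra
\cite[Lemma~3.5]{dmno}, and the core has only the trivial one. So both restrictions are fully
faithful. Since $\FPdim Z(\cG)=(\FPdim\cG)^2$, we have $\FPdim\cG=\FPdim\cC_0$, and both
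restrictions are equivalences.

Consequently $\sum_yd_y\,[F(\one\boxtimes y)]$ is the regular element $\sum_{g\in\Irr\cG}d_g\,[g]$
of the real Grothendieck ring of $\cG$. Multiplication by $[F(x\boxtimes\one)]$ scales this element
by $d_x$. Pairing with $E$ gives $\sum_yn(x,y)\,d_y=d_x\,d_E$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main result: the construction}\label{construction}

\begin{maintheorem}\label{integral}
If $\cC$ is an integral unitary modular category, then $\WW(\cC)$ can be disentangled.
\end{maintheorem}

We first record a way to change the local Hilbert spaces. A site may be a tensor product of several
spins, which we treat separately.

\begin{lemma}[Shrinking]\label{shrink}
Let $e_i$ be terms of a Hamiltonian $H$, supported on pairwise disjoint sets $D_i$ of spins, of
bounded diameter. Replace each $D_i$ by the single spin $\Ran e_i$, placed a bounded distance away,
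and restrict the other terms. The result $H'$ is equivalent to $H$. The QCA used is a product of
unitaries on disjoint bounded clusters.
\end{lemma}

\begin{proof}
By move (a), add a copy of $\Ran e_i$ to $H$, and a copy of $D_i$ to $H'$. Both Hamiltonians now
have the spins $\cH(D_i)\otimes\Ran e_i$ in the $i$th cluster. On this cluster they impose the
projections $e_i\otimes|0\rangle\langle0|$ and $|0\rangle\langle0|\otimes1$, respectively. The two
ranges are tautologically isomorphic, and we extend this isomorphism to a unitary $g_i$ of the
cluster. In each Hamiltonian, multiply every other term by the projections of the clusters which it
meets. This is a move of type (c), and $\bigotimes_ig_i$ conjugates one resulting Hamiltonian into
the other.
\end{proof}

\para{A periodic Heegaard surface.}\label{heegaard}
Let $U$ be a regular neighborhood of the $1$-skeleton of the cubic lattice, with boundary $\Sigma$.
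The closure $U'$ of its complement is a regular neighborhood of the $1$-skeleton of the dual
lattice. The meridians $\mu_e$ of the edges cut $\Sigma$ into six-holed spheres $\Sigma_v$, one for
each vertex. Each face $f$ is crossed by a dual edge, whose meridian $\beta_f\subset\Sigma$ runs
around $f$. These curves cut $\Sigma$ into six-holed spheres $\Sigma'_w$, one for each dual vertex.

\begin{proof}[Proof of Theorem~\ref{integral}]
For each vertex $v$, mark a point of $\Sigma_v\cap\Sigma'_w$, where
$w=v+(\frac12,\frac12,\frac12)$. Every piece of either decomposition then has exactly one marked
point. Label all marked points by the regular object
\[
G=\bigoplus\nolimits_{a\in\Irr\cC}\bC^{d_a}\otimes a,
\]
which exists because $\cC$ is integral. For any object $y$, the space $\Hom(\one,y\otimes G)$ has
dimension $d_y$. We may therefore choose unitary isomorphisms
\begin{equation}\label{regular}
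\Hom(\one,a_1\otimes\dots\otimes a_6\otimes G)\cong\bC^{d_{a_1}}\otimes\dots\otimes\bC^{d_{a_6}}.
\end{equation}
They need satisfy no compatibility conditions.

\step{The skein algebra is a spin system.}
Put $\cH_e=\bigoplus_a\bC^{d_a}\otimes\bC^{d_a}$ on each edge $e$. Let $V$ be a finite connected set
of vertices, and let $U_V$ and $\Sigma_V$ be the corresponding parts of $U$ and $\Sigma$. Fix labels
$\vec a=(a_l)$ on the legs $l$ of $V$. Then \eqref{regular} identifies the skein space of $U_V$, with
its marked points, as
\[
\Sk(U_V;\vec a)\cong\bigotimes_{e\subset V}\cH_e\ \otimes\ \bigotimes_l\bC^{d_{a_l}}.
\]
By \S\ref{algebrafacts}, the action on these spaces identifies the skein algebra of $\Sigma_V$ as
\[
\cA(\Sigma_V)\cong\bigotimes_{e\subset V}\End(\cH_e)\ \otimes\
\bigotimes_l\Big(\bigoplus\nolimits_a\End(\bC^{d_a})\Big).
\]
Thus $\cA(\Sigma_V)$ contains all operators on the edges inside $V$, and is contained in the algebra
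of the edges meeting $V$. These identifications are compatible with enlarging $V$. In the limit, the
skein algebra $\cA(\Sigma)$ is $*$-isomorphic to the algebra of local operators on the edge spins
$\cH_e$. The isomorphism and its inverse change supports by a bounded distance.

\step{The automaton.}
The same argument applies to $U'$, which lies on the other side of $\Sigma$. It identifies
$\cA(\Sigma)^{\mathrm{op}}$ with the local operators on the spins of the \emph{dual} edges.
Transposition on each spin, in a basis adapted to the labels, removes the `op'. Match each dual edge
with an edge by a translation. Comparing our two descriptions of $\cA(\Sigma)$ now gives a QCA
$\alpha$.

Let $B_f\in\cA(\Sigma)$ be the curve $\beta_f$ colored by $\omega$. Seen from $U'$, it is a
meridian, so it projects the dual edge onto the label $\one$ (\S\ref{skeinfacts}). That summand of
the edge spin is one-dimensional. Hence $\alpha$ takes the Hamiltonian $\{B_f\}$ on the edge spins to
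a trivial one.

\step{Comparison with $\WW(\cC)$.}
Let $\ell_v\in\cA(\Sigma)$ project the marked point of $\Sigma_v$ onto the summand $\one\subset G$.
These projections commute with each other and with all $B_f$. Moreover, $\ell_v$ is implied by the
six $B_f$ around the dual vertex $w$: when the six dual edges are labelled by $\one$, the space at
$w$ is $\Hom(\one,G)$, where $\ell_v$ is the identity. So $\{B_f\}$ and $\{B_f,\ell_v\}$ differ by
move (c).

Finally, let $\widetilde H$ be the Walker--Wang Hamiltonian with an extra leg $G$ at each vertex,
supplemented by the single-site terms $\ell_v$. Shrinking along the $\ell_v$ removes the extra legs
and gives $\WW(\cC)$. On the other hand, \eqref{regular} splits each vertex space of $\widetilde H$
into six spins $\bigoplus_a\bC^{d_a}$, one for each half-edge. The edge terms then have disjoint
supports, with ranges $\cH_e$. Shrinking along them gives $\{B_f,\ell_v\}$. By Lemma~\ref{shrink},
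the two results are equivalent.
\end{proof}

\begin{remark}[Where finiteness enters]
Integrality was used only to find $G$ and \eqref{regular}. With infinite-dimensional sites one could
take $G=\bigoplus_a\ell^2\otimes a$ for any $\cC$, and both sides of \eqref{regular} would be
$\ell^2$. Theorem~\ref{main} shows that, outside the integral Witt classes, no other construction
can avoid this failure of dimension counting.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Drinfeld centers}\label{centers}

It remains to pass from a category to its core. The triviality of Walker--Wang models for centers is
generally expected; we need it at the level of Hamiltonians, and so include a proof.

\begin{maintheorem}\label{center}
For a unitary fusion category $\cF$, the Hamiltonian $\WW(Z(\cF))$ can be disentangled, using only
finite-depth circuits in move (b).
\end{maintheorem}

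\begin{proof}
Put the Levin--Wen Hamiltonian of $\cF$ on a fine periodic cellulation of the surface $\Sigma$ of
\S\ref{heegaard}, with no marked points. Choose well-separated cellular annuli around the curves
$\mu_e$, and likewise around the curves $\beta_f$. For each face, add a term $\Omega_f$ which imposes
the Levin--Wen terms of the annulus around $\beta_f$, and projects onto the trivial flux through it.
These commute with one another and with the Levin--Wen terms. Call the result $H_\Sigma$. We simplify
it in two ways, using \S\ref{stringfacts} and Lemma~\ref{shrink}. Before shrinking a cluster, we
always adjoin the product of its terms, by move (c).

\step{Cutting along the $\beta_f$.}
Shrink along the $\Omega_f$. Each annulus becomes a tensor product $N_\one\otimes N'_\one$, and the
terms on its two sides act on the respective factors. The system falls apart into independent
clusters, one for each $\Sigma'_w$. The joint range in each cluster is the space of a six-holed sphere
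with trivial labels, which is one-dimensional. So $H_\Sigma$ is equivalent to a trivial Hamiltonian.

\step{Cutting along the $\mu_e$.}
Shrink instead along the product of the Levin--Wen terms in the annulus around each $\mu_e$. The
annulus becomes $\bigoplus_zN_z\otimes N'_z$, summed over $z\in\Irr Z(\cF)$. Using
Lemma~\ref{shrink} in reverse, replace it by two spins $\bigoplus_zN_z$ and $\bigoplus_zN'_z$, with
a term matching their labels. The Levin--Wen terms on either side lift to act on the adjacent one of
these two spins, preserving its label. We extend each $\Omega_f$ by zero where the labels on its
annuli do not match.

The Levin--Wen terms now fall into disjoint clusters, one for each $\Sigma_v$. Shrinking them leaves
the space
\[
\bigoplus\nolimits_{z_1,\dots,z_6}\Hom_{Z(\cF)}(\one,z_1\otimes\dots\otimes z_6)
\]
at each vertex, and the matching terms become the Walker--Wang edge terms. The composite of our
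identifications is the gluing isomorphism of string-net spaces. Under it, $\Omega_f$ is the curve
$\beta_f$ colored by the Kirby color $\omega$ of $Z(\cF)$, which is the Walker--Wang face term. So
$H_\Sigma$ is also equivalent to $\WW(Z(\cF))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, (ii)$\Rightarrow$(i)]
The algebra $A$ is unitarizable \cite{cggh}, so $\cC_0$ and the fusion category $\cC_A$ of all
$A$-modules are unitary. There is a braided equivalence
$\cC\boxtimes\cC_0^\rev\simeq Z(\cC_A)$ \cite[Cor.~3.30]{dmno}, which can be chosen unitary
\cite{reutter}. Up to move (c), the Walker--Wang Hamiltonian of a Deligne product is the union of
those of its factors, on the tensor product of their spins. If $\cC_0$ is integral, then
$\WW(\cC_0^\rev)$ is equivalent to a trivial Hamiltonian by Theorem~\ref{integral}. Therefore
$\WW(\cC)$ is equivalent to $\WW(Z(\cC_A))$, and Theorem~\ref{center} applies.
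\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Skein spaces and lattice models}\label{skein}

We collect the standard facts used above. Throughout, $\cC$ is a unitary modular category.

\para{Skein spaces.}\label{skeinfacts}
Let $M$ be a compact oriented $3$-manifold with framed boundary points labelled by objects of $\cC$.
Its skein space is spanned by the $\cC$-colored ribbon graphs ending at those points, modulo local
relations \cite{walker,turaev}. For a ball, this is $\Hom(\one,y_1\otimes\dots\otimes y_m)$, where the
$y_i$ are the labels. For a thickened graph, it is the direct sum, over simple labels of the inner
edges, of the tensor product of these spaces over the vertices. By modularity, a meridian of an edge
colored by $\omega$ acts as the projection onto the label $\one$.

\para{The Walker--Wang model.}\label{wwfacts}
We follow \cite{ww,ghkpps}. Let $K$ be a cube of vertices, and put $X=\bigoplus_{a\in\Irr\cC}a$. The
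edge terms in $K$ cut out the skein space of the thickened graph, with $X$ on each leg. The face terms
then cut out the skein space of the ball, and their product realizes the quotient map between the two.

Ribbon graphs in a collar of the boundary act on this space. For the $m$ legs in a disk, this is the
natural action of $\End(X^{\otimes m})$. It is a $*$-representation, once each leg label is weighted
by the appropriate power of its dimension.

An edge term on a leg is a sum of products of two label projections, one on each half of the edge.
If a face meets $K$ in one edge or one vertex, its loop consists of an arc along the boundary of the
ball and an arc outside. Fusing the loop into the two legs which it follows expresses the face term
as a sum of products. In each product, one factor is a boundary ribbon graph near the face, and the
other is an operator on the vertices outside $K$.

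\para{Skein algebras.}\label{algebrafacts}
For a surface $S$ with labelled marked points, $\cA(S)$ is the skein space of $S\times[0,1]$, with the
marked points on both ends. It is a $*$-algebra under stacking and reflection. In the notation of
\S\ref{construction}, for $V$ finite and connected, its action gives a $*$-isomorphism
\[
\cA(\Sigma_V)\xrightarrow{\ \sim\ }\bigoplus\nolimits_{\vec a}\End\big(\Sk(U_V;\vec a)\big).
\]
Indeed, the skein space of a handlebody is the Reshetikhin--Turaev space of its boundary
\cite{turaev}. Both $U_V$ and $\Sigma_V\times[0,1]$ are handlebodies, and the boundary of the latter
is the double of $\Sigma_V$. The isomorphism is then the gluing formula for this double.

\para{String nets.}\label{stringfacts}
The Levin--Wen Hamiltonian \cite{lw} of a unitary fusion category $\cF$ is defined on any cellulated
oriented surface. We use the following description of its ground spaces \cite{kirillov,kkr}.
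\begin{enumerate}\itemsep0ex
\item On an annulus, the joint range of the terms is $\bigoplus_zN_z\otimes N'_z$, summed over the
fluxes $z\in\Irr Z(\cF)$. Here $N_z$ and $N'_z$ are the simple modules over the tube algebras of the
two boundary circles. A term crossing one boundary circle acts on the annulus through the tube algebra
of that circle.
\item On a connected subsurface $S$ together with annular collars, the joint range is
$\bigoplus_{\vec z}\mathcal V(S;\vec z)\otimes\bigotimes_iN'_{z_i}$. Here $\mathcal V(S;\vec z)$ is the
Reshetikhin--Turaev space of $Z(\cF)$ with boundary labels $\vec z$.
\item These identifications are compatible with gluing, and with the action of curves colored by
$Z(\cF)$. The core curve of an annulus, colored by $\omega$, projects onto the flux $z=\one$.
\end{enumerate}

\end{document}
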